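\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rema}{Remark}[section]
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}[1]{\noindent{\bf Proof#1.\ }}
\newcommand{\QED}{\hfill$\Box$\medskip}

\title{Quaternionic K\"ahler Manifolds and Automorphisms of Free Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a lattice in $Sp(n,1)$, $n\ge 2$, or in $F_4^{-20}$. We prove that every homomorphism from $\Gamma$ to the outer automorphism group of a finitely generated free group has finite image. The same is true for the fundamental group of a compact quaternionic K\"ahler manifold of negative scalar curvature. The Bochner formula of the parallel form confines the moduli of the eigenvalues of an element of $\Gamma$, acting on the homology of all finite covers of a graph, to one geometric progression. We show that for an atoroidal fully irreducible automorphism these moduli are dense in some interval.
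\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $M^{4n}$, $n\ge 2$, be a complete quaternionic K\"ahler manifold with parallel $4$-form $\Omega$. Kong, Li and Zhou \cite{KLZ}, extending arguments of Siu \cite{S} and Corlette \cite{C2}, showed that a harmonic function on $M$ with finite Dirichlet integral satisfies the over-determined system $d*(df\wedge\Omega)=0$. They used this to count the ends of $M$. For maps into symmetric spaces, the same integration by parts is the source of the following theorem.

\begin{thm}[Corlette \cite{C1,C2}]\label{cor}
Let $\Gamma$ be a torsion free lattice in $Sp(n,1)$, $n\ge2$, or in $F_4^{-20}$, and let $\sigma:\Gamma\to GL_d(\R)$ be completely reducible. Then there is a $\sigma$-equivariant harmonic map of finite energy from the associated hyperbolic space to $GL_d(\R)/O(d)$, and it is totally geodesic.
\end{thm}

One may ask whether this rigidity persists when the target is not a linear group. The two standard test cases are the mapping class groups and the groups $\Out(F_N)$, where $F_N$ is free of rank $N$. For lattices of higher rank, the first case was settled by Kaimanovich--Masur \cite{KM} and Farb--Masur \cite{FM}, and the second by Bridson and Wade.

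\begin{thm}[\cite{BW}]\label{bw}
Let $\Gamma$ be an irreducible lattice in a connected semisimple Lie group with finite center, no compact factors and real rank at least $2$. Then every homomorphism $\Gamma\to\Out(F_N)$ has finite image.
\end{thm}

These proofs rely on the normal subgroup theorem of Margulis, which fails in rank one. For mapping class groups one can use harmonic maps into the Weil--Petersson completion of Teichm\"uller space instead. This was done by Yeung \cite{Y} and by Daskalopoulos and Mese \cite{DM}, whose work contains the following.

\begin{thm}[\cite{Y,DM}]\label{dm}
Let $\Gamma$ be a lattice in $Sp(n,1)$, $n\ge2$, or in $F_4^{-20}$. Then the image of a homomorphism from $\Gamma$ to the mapping class group of an orientable surface of finite type does not contain two independent pseudo-Anosov elements.
\end{thm}

Outer space has no comparable metric of nonpositive curvature, and to the best of our knowledge the question for $\Out(F_N)$ has remained open for these lattices. In sections 4 and 5 we prove the following three theorems.

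\begin{thm}\label{main}
Let $\Gamma$ be a lattice in $Sp(n,1)$, $n\ge2$, or in $F_4^{-20}$. Then for every $N$, every homomorphism $\Gamma\to\Out(F_N)$ has finite image.
\end{thm}

\begin{thm}\label{qk}
Let $M^{4n}$, $n\ge2$, be a compact quaternionic K\"ahler manifold of negative scalar curvature. Then for every $N$, every homomorphism $\pi_1(M)\to\Out(F_N)$ has finite image.
\end{thm}

Suppose $\Phi\in\Out(F_N)$ is represented by an automorphism $\alpha$. Let $\E(\Phi)$ be the set of moduli of the eigenvalues of $\alpha$ on $H_1(F';\C)$, where $F'$ runs over the characteristic subgroups of finite index in $F_N$. Inner automorphisms act on $H_1(F';\C)$ through a finite group normalized by $\alpha$, so this set does not depend on the choice of $\alpha$.

\begin{thm}\label{dense}
If $\Phi\in\Out(F_N)$ is atoroidal and fully irreducible, then the closure of $\E(\Phi)$ contains an interval of positive length.
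\end{thm}

\begin{rema}
Theorems \ref{bw} and \ref{main} together cover all lattices in connected noncompact simple Lie groups with finite center and property (T). The remaining simple groups are locally isomorphic to $SO(n,1)$ or $SU(n,1)$. Each of these has lattices that map onto $\Z$, so the conclusion fails for them. Theorem \ref{main} also shows that every extension $1\to F_N\to E\to\Gamma\to1$ with $N\ge 2$ is virtually a direct product.
\end{rema}

The link between these theorems is that the parallel form quantizes eigenvalues. If $\gamma\in\Gamma$ has translation length $\ell$ and maps to $\Phi$, then $\E(\Phi)\subset\{e^{j\ell}:j\in\Z\}$. This is incompatible with Theorem \ref{dense}.

Theorem \ref{dense} should be compared with the solutions of McMullen's conjecture by Liu \cite{L} and Hadari \cite{H}. In particular, Hadari proved that $\E(\Phi)\ne\{1\}$ for fully irreducible $\Phi$. From these papers we take the idea of studying extremal faces of the cone of periodic orbits in finite covers. From Liu we also take the use of cubulation, and the comparison of such faces with the degree of an Alexander polynomial. An eigenvalue off the unit circle is not enough for our purpose, since linear representations of $\Gamma$ have many. We have to show that the moduli vary with the cover. The new ingredients are Theorem \ref{face}, which makes a prescribed orbit extremal, and the arithmetic argument of section 4.

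\section{Preliminaries on automorphisms of free groups}

Write $F=F_N$. An element of $\Out(F)$ is \emph{fully irreducible} if no positive power fixes the conjugacy class of a proper nontrivial free factor. It is \emph{atoroidal} if no positive power fixes the conjugacy class of a nontrivial element. We will use the following known facts.

\begin{thm}\label{sub}
Let $S$ be a finitely generated subgroup of $\Out(F)$, with $N\ge3$.
\begin{enumerate}
\item[$(1)$] {\rm(\cite{BL,BW})} If $S\ne1$ acts trivially on $H_1(F;\Z)$, then $S$ maps onto $\Z$.
\item[$(2)$] {\rm(\cite{HM})} Either $S$ contains a fully irreducible element, or a subgroup of finite index in $S$ fixes the conjugacy class of a proper nontrivial free factor.
\item[$(3)$] {\rm(\cite{U})} If $S$ contains a fully irreducible element, then either it contains an atoroidal fully irreducible element, or it lies in the mapping class group of a compact surface with one boundary component and fundamental group $F$.
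\end{enumerate}
\end{thm}

For the rest of this section, and in sections 3 and 4, we fix an atoroidal fully irreducible $\Phi$ represented by $\alpha$. Put
\[
G=\la F,t\mid t^{-1}wt=\alpha(w),\ w\in F\ra ,
\]
and define $\phi:G\to\Z$ by $\phi(F)=0$ and $\phi(t)=1$.

\begin{thm}\label{cube}
The group $G$ is torsion free and hyperbolic {\rm\cite{Br}}, and acts freely and cocompactly on a {\rm CAT(0)} cube complex $Y$ {\rm\cite{HW}}. Every product of finitely many quasiconvex subgroups of $G$ is closed in the profinite topology {\rm\cite{A,HaW,Mi}}. After subdividing $Y$, no element of $G$ exchanges the two sides of a hyperplane, and every nontrivial element translates a geodesic line of the $1$-skeleton, called an axis {\rm\cite{Hg}}.
\end{thm}

By Bestvina and Handel \cite{BH}, $\Phi$ is represented by a train track map $f:R\to R$ on a finite metric graph. Thus $f$ takes vertices to vertices and stretches every edge by a factor $\lambda>1$, and every iterate of $f$ is an immersion on each edge. Let $r$ be the number of edges of $R$, and orient them. Let $\tilde f$ be the lift to the tree $\tilde R$ that corresponds to $\alpha$. Then $G$ acts on $\tilde R\times\Z$ by
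\[
w(x,k)=(\alpha^k(w)x,k),\qquad t(x,k)=(x,k+1).
\]
This action commutes with the map $(x,k)\mapsto(\tilde f(x),k+1)$.

Define a directed graph $\tilde\T$ as follows. Its vertices are the pairs $(e,k)$, with $e$ an edge of $\tilde R$ and $k\in\Z$. There is an arrow $(e,k)\to(e',k+1)$ when $\tilde f(e)$ runs over $e'$. It has sign $\epsilon=\pm1$ according to the direction in which $e'$ is crossed. The group $G$ acts freely on $\tilde\T$ and preserves signs, and $\T=G\backslash\tilde\T$ has $r$ vertices.

Let $G'$ have finite index $D$ in $G$, and put $\T'=G'\backslash\tilde\T$. A \emph{cycle} of $\T'$ is a closed directed path, up to cyclic shift. It is \emph{primitive} if it is not a proper power. A cycle $\sigma$ of length $k$ lifts to a directed line, which is shifted by $k$ under an element $m\in G'$. This element is unique up to conjugacy in $G'$, and $\phi(m)=k$. We evaluate homomorphisms of $G'$ with abelian target on $\sigma$ by means of $m$. We write $\epsilon(\sigma)$ for the product of the signs along $\sigma$.

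\begin{lem}\label{rigid}
There is a primitive cycle $c$ of $\T$ of length $p>r$, with associated element $g\in G$, such that:
\begin{enumerate}
\item[$(1)$] $\la g\ra$ is the stabilizer of the pair of fixed points of $g$ in $\partial G$;
\item[$(2)$] a cycle of any $\T'$ whose element is conjugate in $G$ into $\la g\ra$ lies over a power of $c$.
\end{enumerate}
\end{lem}

\pf{} Since $\lambda>1$, a directed line $(e_k,k)_{k\in\Z}$ determines unique points $x_k\in e_k$ with $\tilde f(x_k)=x_{k+1}$. So a cycle determines a periodic orbit of $f$. Each periodic orbit comes from finitely many primitive cycles, and there are infinitely many primitive cycles.

A periodic Nielsen path is a nontrivial reduced path that some iterate of $f$ fixes up to homotopy relative to its endpoints. It is a concatenation of indivisible ones, and only finitely many points are endpoints of indivisible periodic Nielsen paths \cite[Section 2]{FH}. Choose $c$ of length $p>r$ whose orbit contains none of these points and no vertex. Let $\mathcal L$ be the directed line over $c$ that is shifted by $g$.

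Suppose a directed line $\mathcal L'$ is invariant under $g^k$, with $k>0$. The corresponding points $x_0$ and $x_0'$ are fixed by the same lift of $f^{kp}$. If they were distinct, the arc between them would project to a periodic Nielsen path, contrary to the choice of $c$. Hence $x_0=x_0'$. As the orbit avoids the vertices, $\mathcal L'=\mathcal L$. This gives (2).

An element $m$ stabilizing the pair of fixed points conjugates some $g^k$, $k>0$, to $g^{\pm k}$. The sign is $+$ because $\phi(g)\neq0$. Hence $m\mathcal L=\mathcal L$, and $m\in\la g\ra$ because $c$ is primitive. \QED

For a character $\chi:G'\to\C^*$, consider the functions $\xi$ on the vertices of $\tilde\T$ with $\xi(mv)=\chi(m)\xi(v)$ for $m\in G'$. They form a space of dimension $rD$. Let $A(\chi)$ be the operator on this space given by
\[
(A\xi)(v)=\sum_{v\to v'}\epsilon(v,v')\,\xi(v').
\]
The trace of $A(\chi)^k$ is the sum of $\epsilon(\sigma)\chi(\sigma)$ over the based closed directed paths of length $k$ in $\T'$. Therefore, as power series in $s$,
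\begin{equation}\label{zeta}
\det(1-sA(\chi))=\prod_{\sigma\ \mathrm{primitive}}\big(1-\epsilon(\sigma)\chi(\sigma)s^{\phi(\sigma)}\big).
\end{equation}

\begin{lem}\label{eig}
If $\chi$ has finite order, then every nonzero eigenvalue of $A(\chi)$ is an algebraic unit with modulus in $\E(\Phi)\cup\{1\}$.
\end{lem}

\pf{} Choose a characteristic subgroup $F'$ of finite index in $F$, and an integer $k>0$, such that $\ker\chi$ contains $F'$ and $t^k$. Let $f'$ be the map induced by $\tilde f$ on $R'=F'\backslash\tilde R$. The restriction of $\xi$ to each level is a $1$-cochain on $R'$, and $A(\chi)^k$ acts on it as $(f'^*)^k$.

The exact cochains form a quotient of $C^0(R')$. There $f'^*$ comes from a self-map of a finite set, so its eigenvalues are $0$ or roots of unity. On $H^1(R')=H^1(F')$ the map $f'^*$ is $\alpha^*$, which is given by an invertible integer matrix. \QED

\section{Quaternionic harmonicity and eigenvalues}

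Let $P=GL_d(\R)/O(d)$. Its tangent space at the base point $o$ consists of the symmetric matrices. The geodesics through $o$ are $e^{sX}o$, and the curvature is $R^P(X,Y)Z=-[[X,Y],Z]$. The next theorem is Corlette's vanishing theorem, with the growth condition of \cite[Theorem 3.1]{KLZ}. We include the short proof, since we also need it when $M$ is not locally symmetric.

\begin{thm}\label{boch}
Let $M^{4n}$, $n\ge2$, be a complete quaternionic K\"ahler manifold. Let $u:\tilde M\to P$ be a harmonic map, equivariant under a representation of $\pi_1(M)$. If the energy of $u$ on the balls $B(\rho)\subset M$ about a fixed point is $o(\rho^2)$, then $\nabla du=0$.
\end{thm}

\pf{} Let $I_1,I_2,I_3$ be a local quaternionic structure. The skew endomorphisms annihilating $\Omega$ form the parallel subbundle $\mathfrak{sp}(n)\oplus\mathfrak{sp}(1)$. For the inner product $\la B,B'\ra=\tr(B^TB')$, the projection onto its orthogonal complement $\mathfrak m$ is
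\[
\Pi(B)=\frac34B+\frac14\sum_aI_aBI_a-\frac1{4n}\sum_a\la B,I_a\ra I_a .
\]
Let $\{B_\nu\}$ be an orthonormal basis of $\mathfrak m$. On skew matrices, the map $B\mapsto SBS^T$ has trace $\frac12((\tr S)^2-\tr S^2)$. Hence, for a symmetric matrix $H$ with $\tr H=0$,
\begin{equation}\label{alg}
\sum_\nu\la B_\nu,HB_\nu H\ra=-\frac38|H|^2+\frac{n+2}{8n}\sum_a\tr(I_aHI_aH)\le-\frac{n-1}{4n}|H|^2 .
\end{equation}
The inequality holds because $H\mapsto\sum_aI_aHI_a$ has eigenvalues $1$ and $-3$.

Consider the vector field $V^i=\sum B_\nu^{ij}B_\nu^{kl}\la u_k,u_{jl}\ra$, which descends to $M$. In its divergence the curvature of $M$ drops out, since it takes values in $\mathfrak m^\perp$. We obtain
\[
\mathrm{div}\,V=\sum B_\nu^{ij}B_\nu^{kl}\la u_{ik},u_{jl}\ra-\frac12\sum_\nu\Big|\sum_{i,j}B_\nu^{ij}[u_i,u_j]\Big|^2\le-\frac{n-1}{4n}|\nabla du|^2 ,
\]
where (\ref{alg}) was applied to each component of $\nabla du$.

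Take a cut-off function $\zeta$ that equals $1$ on $B(\rho)$, is supported in $B(2\rho)$, and has $|\nabla\zeta|\le2/\rho$. Multiply by $\zeta^2$ and integrate by parts. Since $|V|\le C|du||\nabla du|$, we get
\[
\int_{B(\rho)}|\nabla du|^2\le \frac{C}{\rho^{2}}\int_{B(2\rho)}|du|^2 .
\]
The right side tends to $0$ as $\rho\to\infty$. \QED

We normalize the quaternionic hyperbolic spaces and the Cayley plane to have sectional curvature in $[-4,-1]$.

\begin{cor}\label{quant}
Let $\Gamma$ be a torsion free lattice in $Sp(n,1)$, $n\ge2$, or in $F_4^{-20}$, and let $\gamma\in\Gamma$ have translation length $\ell$. For every representation $\sigma:\Gamma\to GL_d(\R)$, the moduli of the eigenvalues of $\sigma(\gamma)$ lie in $\{e^{j\ell}:j\in\Z\}$.
\end{cor}

\pf{} Passing to the semisimplification does not change the eigenvalues. So we may use the harmonic map $u$ of Theorem \ref{cor}, which is totally geodesic; in the quaternionic case this is Theorem \ref{boch}. In particular $u$ is Lipschitz. If $\ell=0$, then $\sigma(\gamma)$ has translation length $0$ on $P$, and all the moduli equal $1$.

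Suppose $\ell>0$, and let $e$ be a unit vector tangent to the axis of $\gamma$. Choose a unit vector $e'\perp e$ with $R(e,e')e=4e'$ and $R(e',e)e'=4e$. In the quaternionic case we can take $e'=I_1e$. We may assume that $u$ sends the foot point of $e$ to $o$. Put $X=du(e)$ and $X'=du(e')$.

Since $du$ is parallel, it intertwines the curvature tensors. Hence
\[
[X,[X,X']]=4X',\qquad [X',[X',X]]=4X .
\]
The matrices $X_\pm=\frac12X'\pm\frac14[X,X']$ then satisfy $[X,X_\pm]=\pm2X_\pm$ and $[X_+,X_-]=X$. By the representation theory of $\mathfrak{sl}_2$, the eigenvalues of $X$ are integers.

By equivariance, $e^{-\ell X}\sigma(\gamma)$ fixes every point $e^{sX}o$. So it is an orthogonal matrix commuting with $X$, and the corollary follows. \QED

\section{Extremal cycles}

In this section we make the cycle $c$ of Lemma \ref{rigid} extremal in the homology of a finite cover.

\begin{thm}\label{face}
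There are a normal subgroup $G'$ of finite index in $G$ and a homomorphism $\theta:G'\to\Z$ such that:
\begin{enumerate}
\item[$(1)$] $\theta(\sigma)\ge0$ for every cycle $\sigma$ of $\T'$;
\item[$(2)$] every cycle with $\theta(\sigma)=0$ lies over a power of $c$;
\item[$(3)$] $\theta(\sigma)=0$ for at least one cycle.
\end{enumerate}
\end{thm}

\pf{} These properties pass to subgroups of finite index, so we need not arrange that $G'$ is normal. We will choose a large integer $q$, and then a much larger number $L$. The letters $C$ and $\kappa$ denote positive constants that do not depend on $q$, $L$ or $\sigma$. Distances are measured in the $1$-skeleton of $Y$, which is hyperbolic. When measuring distances, we identify a hyperplane with its carrier, which is convex.

\medskip
{\bf Part 1.} Let $a$ be an axis of $g$, with translation length $\tau$. Let $H$ be a hyperplane crossing $a$, and let $o$ be an endpoint of the edge where it crosses. The stabilizer $W$ of $H$ acts cocompactly on $H$, and so is quasiconvex.

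The hyperplanes $g^jH$ are distinct, because a geodesic crosses a hyperplane at most once. Hence $W\cap\la g\ra=1$. Only finitely many of them meet a given ball, so $d(g^jo,H)\to\infty$ as $|j|\to\infty$. By convexity and hyperbolicity, the Gromov products $(x|y)_o$ with $x\in a$ and $y\in H$ are therefore bounded. This gives the first of three facts that we need.

\begin{enumerate}
\item[(a)] For $x\in a$ we have $d(x,H)\ge d(x,o)-C$. Let $|j|\ge C$. A geodesic from a point of $H$ to a point of $g^jH$ is within Hausdorff distance $C$ of a path made of a geodesic in $H$, the segment $[o,g^jo]$ of $a$, and a geodesic in $g^jH$. It passes within $C$ of $o$, and later within $C$ of $g^jo$. In particular, $d(H,g^jH)\ge|j|\tau-C$.
\end{enumerate}

The second fact is the usual bound on overlaps of axes in a hyperbolic group, combined with Lemma \ref{rigid}(1).

\begin{enumerate}
\item[(b)] For each $D_1$ there is $D_2$ with the following property. If $v,v'\in G$ and a segment of $va$ of length $D_2$ lies within $D_1$ of $v'a$, then $v'\in v\la g\ra$.
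\end{enumerate}

Choose an integer valued function $h$ on the vertices of $Y$ with $h(o)=0$ and $h(mx)=h(x)+\phi(m)$. By cocompactness, $h$ is Lipschitz. Map the vertices of $\tilde\T$ equivariantly to vertices of $Y$. A directed line becomes a sequence with bounded steps, along which $h$ differs from the level by a bounded amount. Hence it is a quasigeodesic with uniform constants. The Morse lemma now gives the third fact.

\begin{enumerate}
\item[(c)] If $m$ is the element of a cycle and $b$ is an axis of $m$, oriented in the direction of translation, then
\[
h(b(s'))-h(b(s))\ge\kappa(s'-s)-C\qquad\text{for }s'\ge s .
\]
\end{enumerate}

{\bf Part 2.} The elements $y\in G$ with $d(H,yH)\le L$ form finitely many double cosets $Wy_iW$. By Theorem \ref{cube}, the set $W\la g^q\ra W$ is closed in the profinite topology. So there is a normal subgroup $G_0$ of finite index such that each $y_i$ outside $W\la g^q\ra W$ is also outside $W\la g^q\ra WG_0$. Put
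\[
G'=\la g^q\ra G_0,\qquad \mathcal H=\{mH:m\in G'\}.
\]
If $y\in G'\cap Wy_iW$, then $y_i\in W\la g^q\ra WG_0$. Therefore $y_i$, and hence $y$, lies in $W\la g^q\ra W$. This proves the following.

\begin{enumerate}
\item[(d)] If $K,K'\in\mathcal H$ are distinct and $d(K,K')\le L$, then $(K,K')=(vH,vg^{qj}H)$ for some $v\in G$ and $j\ne0$.
\end{enumerate}

By (a) and (d), distinct members of $\mathcal H$ are at distance at least $q\tau-C$, provided $L\ge q\tau$. In particular they are disjoint. Moreover, the only members that cross $a$ are the $g^{qj}H$, since any other would be within $q\tau/2+1$ of one of these.

Call the side of $H$ that contains the forward end of $a$ positive, and transport this choice to $\mathcal H$ by $G'$. For $m\in G'$, let $\eta(m)$ be the signed number of members of $\mathcal H$ separating a vertex $x$ from $mx$. This does not depend on $x$, and $\eta:G'\to\Z$ is a homomorphism with $\eta(g^q)=1$. Set
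\[
\theta=\phi-qp\,\eta .
\]
Then $\theta(g^q)=0$, which gives (3).

\medskip
{\bf Part 3.} Let $m\in G'$ be the element of a cycle, and let $b$ be an axis of $m$. If $b$ crosses no member of $\mathcal H$, then $\theta(m)=\phi(m)>0$. Otherwise, let $K_i$, $i\in\Z$, be the members that it crosses, in order. Let $b(s_i)$ be the initial vertex of the edge crossing $K_i$. We have $mK_i=K_{i+\nu}$ for some $\nu\ge1$, and $\eta(m)\le\nu$.

Call $i$ \emph{short} if $s_{i+1}-s_i\le L/2$, and \emph{long} otherwise. For short $i$, use (d) to write
\[
(K_i,K_{i+1})=(v_iH,\,v_ig^{qj_i}H).
\]
By (a), between $s_i$ and $s_{i+1}$ the line $b$ passes near $v_io$ and later near $v_ig^{qj_i}o$. The values of $h$ at these two points differ by $qpj_i$. By (c), $j_i\ge1$ when $q$ is large.

We claim that
\begin{equation}\label{chain}
v_{i+1}=v_ig^{qj_i}\qquad\text{if $i$ and $i+1$ are both short.}
\end{equation}
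By (d), we can write $(K_i,K_{i+2})=(vH,vg^{qj}H)$. Consider the points of $b$ between $s_i$ and $s_{i+1}$ that lie within $C$ of the middle third of $v_i[o,g^{qj_i}o]$. By (a), they are at distance at least $q\tau/3-C$ from $K_i$ and from $K_{i+1}$. They are at least as far from $K_{i+2}$, because $K_{i+1}$ separates them from it.

Apply (a) to the pair $(K_i,K_{i+2})$. For large $q$, it shows that these points lie within $C$ of $va$. Then (b) gives $v_i\in v\la g\ra$. The same argument between $s_{i+1}$ and $s_{i+2}$ gives $v_{i+1}\in v\la g\ra$. So $v_{i+1}^{-1}v_ig^{qj_i}$ lies in $W\cap\la g\ra=1$, and the claim is proved.

Suppose first that every index is short. By (\ref{chain}), $b$ and $v_0a$ have the same endpoints at infinity. By Lemma \ref{rigid}(1), $m=v_0g^kv_0^{-1}$ for some $k$. From $mK_0=K_\nu$ we get $k=q(j_0+\dots+j_{\nu-1})\ge q\nu$. Hence $\theta(m)\ge0$. By Lemma \ref{rigid}(2), the cycle lies over a power of $c$.

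Now suppose that some index is long, and put $h_i=h(b(s_i))$. If $i,\dots,i'-1$ are short, then (\ref{chain}) and (c) give
\[
h_{i'}-h_i\ge\phi(v_{i'-1}g^{qj_{i'-1}})-\phi(v_i)-C\ge(i'-i)\,qp-C .
\]
If $i'$ is long, then (c) gives $h_{i'+1}-h_{i'}\ge\kappa L/2-C$. We choose $L$ so large that the sum of these two estimates yields
\[
h_{i'+1}-h_i>(i'+1-i)\,qp ,
\]
including the case $i=i'$. A suitable period of $\nu$ consecutive indices is a union of such blocks. Summing over them gives $\phi(m)>\nu qp$, so $\theta(m)>0$. This proves (1) and (2). \QED

\section{Eigenvalues on finite covers}

\pf{ of Theorem \ref{dense}} Assume that the closure of $\E(\Phi)$ has empty interior. Take $G'$ and $\theta$ from Theorem \ref{face}, and let $D=[G:G']$. We will show that $p\le r$, contrary to Lemma \ref{rigid}.

Let $\Lambda$ be $H_1(G';\Z)$ modulo torsion, and let $[\sigma]\in\Lambda$ be the class of a cycle. Write $\Lambda=\Lambda_0\oplus\Z$, where $\Lambda_0=\ker\phi$. Let $T$ be the generator of the second summand with $d_0=\phi(T)>0$. By (\ref{zeta}),
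\begin{equation}\label{Delta}
\Delta=\prod_{\sigma\ \mathrm{primitive}}\big(1-\epsilon(\sigma)[\sigma]\big)
\end{equation}
is a polynomial in $\Z[\Lambda_0][T]$. It has constant term $1$, and its degree with respect to $\phi$ is at most $rD$. We normalize all factors of $\Delta$ to have constant term $1$ as polynomials in $T$.

Let $\mathbb U$ be the compact torus of unitary characters of $\Lambda_0$. If $Q$ is a factor of $\Delta$ of degree $d$ in $T$, and $\chi\in\mathbb U$, write
\[
Q(\chi,T)=\prod_{j=1}^d(1-x_jT).
\]
We call the $x_j$ the \emph{inverse roots} of $Q$ at $\chi$. The nonzero ones are $d_0$-th powers of eigenvalues of $A(\chi)$, where $\chi$ is extended by $\chi(T)=1$.

\medskip
{\bf Part 1.} The numbers $|x_j|$, arranged in increasing order, are continuous on $\mathbb U$. Characters of finite order are dense. By Lemma \ref{eig} and our assumption, these functions take values in a closed set with empty interior. Since $\mathbb U$ is connected, they are constant. None of them is zero, because the leading coefficient of $Q$ does not vanish identically on $\mathbb U$.

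We claim that if $Q$ is irreducible over $\C$, then all its inverse roots have the same modulus. Let $\mu$ be the largest modulus, and put
\[
Q^*(\chi,T)=T^d\,\overline Q(\chi^{-1},\mu^{-2}T^{-1}),
\]
where the bar conjugates the coefficients. This is an element of $\C[\Lambda_0][T]$. At $\chi\in\mathbb U$ its inverse roots are $\mu^2/\bar x_j$.

Thus $Q$ and $Q^*$ have a common root at every $\chi\in\mathbb U$. Their resultant vanishes on $\mathbb U$, and hence identically. So $Q$ divides $Q^*$. As the degrees agree, the two have the same inverse roots. Therefore $\mu^2/|x_j|\le\mu$ for every $j$, which proves the claim.

\medskip
{\bf Part 2.} By (\ref{Delta}) and Theorem \ref{face}(1), $\theta\ge0$ on every monomial of $\Delta$. The same is true for each factor. Indeed, the minimum of $\theta$ over the monomials is additive under products, and it is at most $0$ for each factor.

Let $Q^\theta$ be the sum of the terms of $Q$ on which $\theta=0$. The map $Q\mapsto Q^\theta$ is multiplicative, and
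\begin{equation}\label{facepoly}
\Delta^\theta=\prod_{\sigma\ \mathrm{primitive},\ \theta(\sigma)=0}\big(1-\epsilon(\sigma)[\sigma]\big).
\end{equation}
This product is finite by Theorem \ref{face}(2). In particular, the inverse roots of $\Delta^\theta$ have modulus $1$ on $\mathbb U$. We claim that
\begin{equation}\label{div}
\Delta^\theta\ \text{ divides }\ \Delta .
\end{equation}
It suffices to show that $Q^\theta=Q$ for every factor $Q$ that is irreducible over $\mathbb Q$ and has $Q^\theta\ne1$.

Write $Q=Q_1\cdots Q_k$, with each $Q_i$ irreducible over $\C$. These factors are Galois conjugate, so $Q_i^\theta\ne1$ for every $i$. Let $\mu_i$ be the common modulus of the inverse roots of $Q_i$.

Fix $\chi\in\mathbb U$ with $Q_i^\theta(\chi,T)\ne1$. Multiply each monomial $v$ of $Q_i$ by $z^{\theta(v)}$, and evaluate at $\chi$. The result is a polynomial in $z$ and $T$. The largest modulus of its inverse roots is the spectral radius of a companion matrix depending polynomially on $z$, so it obeys the maximum principle. It equals $\mu_i$ for $|z|=1$. At $z=0$ it equals $1$, by (\ref{facepoly}). Hence $\mu_i\ge1$ for every $i$.

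On the other hand, at the trivial character $Q$ has integer coefficients. By Lemma \ref{eig} and Part 1, its inverse roots there are algebraic units. Their product is therefore $\pm1$, and so every $\mu_i$ equals $1$.

By Jensen's formula, $Q$ has Mahler measure $1$. A theorem of Boyd \cite{B} says that an integer Laurent polynomial of Mahler measure $1$ is, up to sign and a monomial, a product of cyclotomic polynomials evaluated at monomials. As $Q$ is irreducible with constant term $1$, its monomials lie on one line through the origin of $\Lambda$. Since $Q^\theta\ne1$, the function $\theta$ vanishes on this line. So $Q^\theta=Q$, and (\ref{div}) is proved.

\medskip
{\bf Part 3.} Let $\mathcal C$ be the set of primitive cycles of $\T'$ lying over powers of $c$. Their lengths add up to $Dp$, so
\[
\Delta_c=\prod_{\sigma\in\mathcal C}\big(1-\epsilon(\sigma)[\sigma]\big)
\]
has degree $Dp$ with respect to $\phi$. The group $G/G'$ permutes $\mathcal C$ transitively. The translates of $\theta$ under this group also satisfy Theorem \ref{face}, and hence (\ref{div}). Every $\sigma\in\mathcal C$ is annihilated by one of them.

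Let $Q$ be an irreducible factor of $\Delta_c$. It divides $1-\epsilon(\sigma)[\sigma]$ for some $\sigma\in\mathcal C$. Choose a translate $\theta'$ of $\theta$ with $\theta'(\sigma)=0$. If $Q$ also divides $1-\epsilon(\sigma')[\sigma']$, then $[\sigma']$ is proportional to $[\sigma]$, so $\theta'(\sigma')=0$. By (\ref{facepoly}) and Theorem \ref{face}(2), $Q$ has the same multiplicity in $\Delta_c$ as in $\Delta^{\theta'}$. By (\ref{div}), its multiplicity in $\Delta$ is at least as large.

It follows that $\Delta_c$ divides $\Delta$. Comparing degrees gives $Dp\le rD$, which is the desired contradiction. \QED

\section{Finiteness of homomorphisms}

\pf{ of Theorem \ref{main}} Subgroups of finite index in $\Gamma$ are again lattices. By property (T) they are finitely generated and have finite abelianization. We argue by induction on $N$, for all lattices at once. For $N\le2$ the group $\Out(F_N)$ is virtually free, and the result is clear. Let $N\ge3$, and let $\psi:\Gamma\to\Out(F)$ be a homomorphism. By Theorem \ref{sub}(2) and (3) there are three cases.

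\medskip
{\bf Case 1.} Suppose that a subgroup of finite index fixes the conjugacy class of a proper nontrivial free factor $F_0$. It acts by outer automorphisms on $F_0$, and on the quotient of $F$ by the normal closure of $F_0$. Both actions are finite by induction.

So a smaller subgroup of finite index acts trivially on $H_1(F_0;\Z)$ and on $H_1(F;\Z)/H_1(F_0;\Z)$. It then acts on $H_1(F;\Z)$ through a free abelian group, and hence trivially. By Theorem \ref{sub}(1), it lies in the kernel of $\psi$.

\medskip
{\bf Case 2.} Suppose that $\psi(\Gamma)$ contains a fully irreducible element and lies in the mapping class group of a surface with one boundary component. That element is pseudo-Anosov. After passing to a subgroup of finite index, and to the orientation cover if necessary, we may assume that the surface is orientable and that its orientation is preserved.

The image is infinite, so by property (T) it is not virtually cyclic. It therefore contains two independent pseudo-Anosov elements \cite{MP}. This contradicts Theorem \ref{dm}.

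\medskip
{\bf Case 3.} Suppose that $\Phi=\psi(\gamma)$ is atoroidal and fully irreducible. Let $\alpha$ represent $\Phi$, and let $\ell$ be the translation length of $\gamma$. Consider
\[
E=\{(\gamma',\beta)\in\Gamma\times\mathrm{Aut}(F):\ \beta\text{ represents }\psi(\gamma')\}.
\]
This is an extension of $\Gamma$ by $F$, so it is finitely generated.

Let $F'$ be a characteristic subgroup of finite index in $F$, and let $\sigma$ be the representation of $E$ on $H_1(F';\R)$. The group $\sigma(F)$ is finite. By Selberg's lemma, there is a subgroup $E_1$ of finite index in $E$ such that $\sigma(E_1)$ and the image $\Gamma_1$ of $E_1$ in $\Gamma$ are both torsion free. Then $\sigma$ is trivial on $E_1\cap F$, so it descends to a representation of $\Gamma_1$.

Choose $k>0$ with $(\gamma,\alpha)^k\in E_1$. By Corollary \ref{quant}, the eigenvalues of $\alpha^k$ on $H_1(F';\C)$ have moduli in $\{e^{jk\ell}:j\in\Z\}$. Since $F'$ was arbitrary,
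\[
\E(\Phi)\subset\{e^{j\ell}:j\in\Z\}.
\]
This contradicts Theorem \ref{dense}.

\medskip
Only Case 1 can occur, so $\psi$ has finite image. \QED

\pf{ of Theorem \ref{qk}} A quaternionic K\"ahler manifold of nonzero scalar curvature is Einstein and locally irreducible \cite[Chapter 14]{Be}. If $M$ is locally symmetric, then $\tilde M$ is either quaternionic hyperbolic space or an irreducible symmetric space of noncompact type and higher rank. In that case Theorem \ref{main} or Theorem \ref{bw} applies.

Suppose that $M$ is not locally symmetric. By irreducibility, a nonconstant totally geodesic map $\tilde M\to P$ would be a homothetic immersion, and this would make $\tilde M$ symmetric. So by Theorem \ref{boch}, every equivariant harmonic map is constant. Since such a map exists for each completely reducible representation \cite{C1}, these representations are all bounded. The same argument applies to the finite covers of $M$, and with $d=1$ it shows that they have first Betti number zero.

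Now let $\psi:\pi_1(M)\to\Out(F_N)$ be a homomorphism. We may assume $N\ge3$, because $\Out(F_N)$ is virtually free otherwise. The semisimplification of the action on $H_1(F_N;\mathbb Q)$ preserves a lattice and is bounded, so it has finite image. Hence a subgroup of finite index acts unipotently on $H_1(F_N;\Z)$. This subgroup has finite abelianization, so it acts trivially there. By Theorem \ref{sub}(1), it lies in the kernel of $\psi$. \QED

\end{document}
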